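# Effective resistances and spectral dimensions for long-range percolation with a general kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider long-range percolation with an arbitrary non-increasing kernel on a graph with volume growth $r^a$ and walk dimension $w$, such as $\mathbb Z^d$, a nilpotent group, or a Sierpiński gasket or carpet. We prove that the effective resistance at distance $r$ is
$$\exp\int_1^r \frac{\mathrm dg}{g+M},$$
up to constant factors in front and in the edge intensity. Here $g$ is the resistance of the underlying graph, $M$ is the truncated $w$-th moment of the kernel, and the constants do not depend on the kernel. The formula solves the effective medium equations. We deduce the spectral dimension for every power-law kernel on every such graph, except for the critical kernel $\beta r^{-2a}$ when $w>a$. In that case we place it strictly between the spectral dimension of the underlying graph and $2$, with bounds of the correct order as $\beta\to0$ and as $\beta\to\infty$.

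## 1. Introduction

Long-range percolation (LRP) adds random shortcuts to a graph, and a basic question is how much they change the random walk. On $\mathbb Z$ the most delicate kernel is $\beta|x-y|^{-2}$. For this kernel, Ding, Fan and Huang [DFH25] proved that resistances grow like $n^{\delta(\beta)}$ for some $\delta(\beta)\in(0,1)$, and Fan and Huang [FH25] deduced that the spectral dimension is $2/(1+\delta(\beta))$. These proofs use the order structure of the line and the exact self-similarity of the kernel. In this paper we give one explicit formula for resistances that needs neither.

Let $\Gamma$ be an infinite connected graph with graph distance $d$ and closed balls $B(x,r)$. For a pair $e=\{x,y\}$ write $d(e)=d(x,y)$ and $\nabla_ef=f(x)-f(y)$, with an arbitrary fixed orientation. Let $\mathcal D_0(f)$ be the sum of $(\nabla_e f)^2$ over the edges of $\Gamma$. We assume that there are constants $2\le w\le a+1$ and $A\ge1$ such that the following hold for all $x\in\Gamma$ and $r\ge1$.

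- **(V)** $A^{-1}r^a\le \#B(x,r)\le Ar^a$.
- **(P)** For every $f$, we have $\sum_{y,z\in B(x,r)}(f(y)-f(z))^2\le Ar^{a+w}\sum_{e}(\nabla_ef)^2$, where $e$ runs over the edges of $\Gamma$ in $B(x,Ar)$.
- **(C)** There is $\varphi:\Gamma\to[0,1]$, equal to $1$ on $B(x,r)$ and to $0$ off $B(x,2r)$, with $\mathcal D_0(\varphi)\le Ar^{a-w}$.

These conditions hold whenever $\Gamma$ has two-sided sub-Gaussian heat kernel estimates with exponents $a$ and $w$; see [GT02, BB04]. The examples include all transitive graphs of polynomial growth, for which $w=2$, and the graphical Sierpiński gaskets and carpets. Every pair with $2\le w\le a+1$ occurs [Bar04]. We put $\zeta=w-a\le 1$.

Let $J:[1,\infty)\to[0,1]$ be non-increasing with $\sum_n n^{a-1}J(n)<\infty$. Let the intensities $\mu(e)$ satisfy
$$A^{-1}J(d(e))\le \mu(e)\le AJ(d(e)).$$
The LRP graph contains the edges of $\Gamma$, and contains each other pair $e$ independently with probability $1-\exp(-\mu(e))$. Let $\mathcal D(f)$ be the sum of $(\nabla_ef)^2$ over its edges. Let $p_t(x,y)$ be the heat kernel of the walk that crosses each edge at rate one. The effective resistance and the Green function are
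$$R(x,y)=\sup_f\frac{(f(x)-f(y))^2}{\mathcal D(f)},\qquad G_m(x)=\int_0^\infty \mathrm e^{-mt}p_t(x,x)\,\mathrm dt=\sup_f\frac{f(x)^2}{\mathcal D(f)+m\|f\|_2^2},$$
where the suprema are over finitely supported $f\neq 0$. On a recurrent graph the support restriction does not affect $R$.

For $r\ge1$ define
$$g(r)=1+\int_1^ru^{\zeta-1}\,\mathrm du,\qquad M(r)=\sum_{i\ge0}2^{ai}J(2^i)\,(2^i\wedge r)^w .$$
Thus $g$ is the order of the resistance in $\Gamma$, and $M(r)\asymp\sum_n n^{a-1}J(n)(n\wedge r)^w$ is a truncated moment of the kernel. For $\kappa>0$ put
$$\Theta_\kappa(r)=\exp\int_1^r\frac{g'(u)\,\mathrm du}{g(u)+\kappa M(u)},\qquad S_\kappa(r)=\frac{g(r)+\kappa M(r)}{r^w\,\Theta_\kappa(r)}. \tag{1.1}$$
Changing $\kappa$ amounts to multiplying the kernel by a constant. Our main result is the following.

**Theorem 1.1.** *There is $K<\infty$, depending only on $a,w,A$, such that the following hold for every kernel $J$.*

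(1) *If $d(x,y)=r\ge1$, then*
$$K^{-1}\Theta_K(r)\le \Big(\mathbb E\frac1{1+R(x,y)}\Big)^{-1}\le \mathbb E[1+R(x,y)]\le K\,\Theta_{1/K}(r). \tag{1.2}$$

(2) *For all $x\in\Gamma$, $r\ge1$ and $m>0$,*
$$\mathbb E\frac1{1+G_m(x)}\le \frac K{\Theta_K(r)}\ \text{ if } m\le S_K(r),\qquad \mathbb E[1+G_m(x)]\le K\,\Theta_{1/K}(r)\ \text{ if } m\ge S_{1/K}(r).$$

Markov's inequality turns (1.2) into two-sided bounds in probability. In particular, $\log(1+R)$ is comparable to $\int_1^r\mathrm dg/(g+M)$, up to a tight additive error and with constants independent of the kernel.

For power-law kernels the integral can be evaluated.

**Corollary 1.2.** *Let $w\ge a$ and $J(r)=1\wedge\beta r^{-s}$. There is $K$, depending only on $a,w,A$, such that the two middle terms of (1.2) lie between the following quantities. The constants $c,C>0$ depend only on $a,w,A,\beta$.*

(1) *If $s=2a$, they lie between $c\,g(r)^{\delta_-}$ and $C\,g(r)^{\delta_+}$, where*
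$$\delta_-=\frac1{1+K\beta},\qquad \delta_+=\frac1{1+\beta/K}.$$

(2) *If $w>a$ and $s=2a+\varepsilon$ with $0<|\varepsilon|\le\zeta/2$, they lie between*
$$c\Big(\frac{r^\varepsilon+K\beta}{1+K\beta}\Big)^{\zeta/\varepsilon}\quad\text{and}\quad C\Big(\frac{r^\varepsilon+\beta/K}{1+\beta/K}\Big)^{\zeta/\varepsilon}.$$

So in every recurrent geometry, critical LRP raises the resistance to a power strictly between $0$ and $1$. The result is a power of $r$ on $\mathbb Z$ and on the Sierpiński gasket, and a power of $\log r$ on $\mathbb Z^2$.

Next, put $\bar p(t)=\sup_x\mathbb E\,p_t(x,x)$. For a transitive model this is the annealed return probability. Let $\underline d_s$ and $\overline d_s$ be the lower and upper limits of $-2\log\bar p(t)/\log t$ as $t\to\infty$.

**Theorem 1.3.** *Let $J(r)=1\wedge\beta r^{-s}$ with $\beta>0$ and $s>a$.*

(1) *Unless $w>a$ and $s=2a$,*
$$\underline d_s=\overline d_s=\begin{cases}2a/(s-a),& s<\min\{2a,a+w\},\\ 2a/w,& s\ge\min\{2a,a+w\}.\end{cases}$$

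(2) *If $w>a$ and $s=2a$, then, with $\delta_\pm$ as above for a suitable $K=K(a,w,A)$,*
$$\frac{2a}{w}<\frac{2a}{a+\zeta\delta_+}\le\underline d_s\le\overline d_s\le\frac{2a}{a+\zeta\delta_-}<2 .$$

**Remark 1.4.** (1) Changing the edges of bounded length changes $\mathcal D$ by a bounded factor, so Corollary 1.2 applies to the model of [DFH25, FH25]. In that model, both $R(0,[-n,n]^c)$ and the largest mean resistance inside $[0,n)$ have expectation of order $n^{\delta(\beta)}$; see [DFH25] and [FH25, Lemma 3.2]. Comparing them with $R(0,n+1)$ and $R(0,n-1)$ gives
$$\frac1{1+K\beta}\le\delta(\beta)\le\frac1{1+\beta/K}\qquad\text{for all }\beta>0,$$
with an absolute constant $K$.

(2) When $w>a$, the spectral dimension jumps at $s=2a$. Corollary 1.2(2) describes the crossover. For fixed $\beta$, the resistance stays near the level $\exp(\mathrm{const}/|\varepsilon|)$ at large distances when $\varepsilon<0$. When $\varepsilon>0$ it is eventually $g(r)$ divided by a factor of this form.

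(3) We do not identify $K$. We also do not prove that $\underline d_s=\overline d_s$ in Theorem 1.3(2), since $\Gamma$ is not assumed to be self-similar.

Formula (1.1) has a simple meaning. A long edge can only be reached through the resistance $\Theta$ surrounding its endpoints, so it acts as a conductance $1/\Theta$. If $\sigma(r)$ is the conductivity at scale $r$, this suggests
$$\Theta'=g'/\sigma,\qquad \sigma'=\kappa M'/\Theta. \tag{1.3}$$
Then $\sigma\Theta=g+\kappa M$, and (1.1) follows.

The proof rests on two differential inequalities for networks with Poisson edges, given in Section 2. One bounds the mean resistance while edges are added. The other bounds the mean conductance while edges are removed. Adding or removing edges of all lengths at the same rate loses too much, so the main work, in Section 3, is to choose the schedules. Section 4 treats power-law kernels.

### 1.1. Related work

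Berger [Ber02] proved recurrence for $s\ge2d$ on $\mathbb Z^d$, $d=1,2$; see also [Bäu23]. Misumi [Mis08] estimated box-to-box resistances for power-law kernels on $\mathbb Z^d$, and Kumagai and Misumi [KM08] obtained heat kernel bounds on $\mathbb Z$ for $s>2$. Can, Croydon and Kumagai [CCK22] found the spectral dimension on $\mathbb Z^d$ for $(d,s)\ne(1,2)$. Theorem 1.3(1) extends their values to general graphs.

For $(d,s)=(1,2)$, a polynomial lower bound on the resistance was proved in [DFH24], and the existence of $\delta$ in [DFH25]. The heat kernel was then studied in [FH25, FHK26]. Bäumler and Hutchcroft [BH26] proved that a resistance exponent exists for a broad class of self-similar quotients of the line. Theorem 1.1 does not give the existence of an exponent. It gives explicit two-sided bounds without self-similarity, and its proof uses none of these results.

The heuristic (1.3) is a form of the effective medium approximation of Bruggeman [Bru35] and Kirkpatrick [Kir73]. Thiel and Sokolov [TS16] applied that approximation, non-rigorously, to long-range jumps. Lemma 2.5 below is modelled on the differential version of the approximation. Following an inverse matrix through rank-one updates is also familiar from [BSS12]. In Section 4 we use the idea, from [SS11], of controlling a sampled Laplacian through effective resistances.

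**Notational conventions.** In Sections 2 and 3, the constants $c,C$ depend only on $a,w,A$. In particular they do not depend on $J$, $\kappa$ or $m$. We write $\|\cdot\|$ for the $\ell^2$ norm with respect to counting measure, and
$$V_i=2^{ai},\qquad \Psi_i=2^{wi},\qquad \lambda_i=V_iJ(2^i).$$
A pair $e$ has *class* $i$ if $2^i\le d(e)<2^{i+1}$. In that case $\mu(e)\le A\lambda_i/V_i$.

## 2. General setting and preparations

We use two standard facts about networks. First, if $f\in\ell^2$ has finite energy, then the finitely supported functions $\operatorname{sgn}(f)(|f|-\varepsilon)_+$ converge to $f$ in norm and in energy. So the variational problems below may be posed in $\ell^2$. Second, when $m>0$, their values converge as a network increases to a limit. This follows by taking a pointwise convergent subsequence of optimizers and applying Fatou's lemma.

### 2.1. The effective medium

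Fix $\kappa$ and drop it from the notation. Extend $\Theta$ by $1$ on $[0,1]$, and set $\sigma=(g+\kappa M)/\Theta$. Write $\Theta_l,\sigma_l,S_l$ for the values at $2^l$, so that $S_l=\sigma_l/\Psi_l$. Put $\Delta_l=1/(V_lS_l)$.

**Lemma 2.1.** *The functions $\Theta$ and $\sigma$ are non-decreasing, and $\Theta(r)/r$ and $S$ are non-increasing. Moreover $\Delta_l\le\Theta_l$, $\Theta_{l+1}-\Theta_l\asymp\Delta_l$, and*
$$1+\kappa\sum_i\frac{\lambda_i\Psi_{i\wedge l}}{\Theta_{i\wedge l}}\le\sigma_l\le1+2\kappa\sum_i\frac{\lambda_i\Psi_{i\wedge l}}{\Theta_{i\wedge l}}, \tag{2.1}$$
$$\sigma_l-\sigma_n\ge\frac{3\kappa}4\sum_{i>n}\frac{\lambda_i\Psi_{i\wedge l}}{\Theta_{i\wedge l}}\qquad(n<l). \tag{2.2}$$

*Proof.* Since $\zeta\le1$, we have $g(r)\ge r^\zeta=rg'(r)$. This shows that $\Theta(r)/r$ is non-increasing and that $\Delta_l\le\Theta_l$.

Differentiating (1.1) gives (1.3), and therefore
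$$\sigma(r)=1+\kappa\sum_i\lambda_i\int_0^{2^i\wedge r}\frac{wu^{w-1}}{\Theta(u)}\,\mathrm du .$$
Hence $\sigma$ is non-decreasing and $\sigma(r)/r^w$ is non-increasing. Together with $\Theta'=g'/\sigma$, this gives $\Theta_{l+1}-\Theta_l\asymp\Delta_l$. Finally, (2.1) and (2.2) follow from $w\ge2$ and the bounds $(u/r)\Theta(r)\le\Theta(u)\le\Theta(r)$ for $u\le r$. ∎

### 2.2. Deterministic networks

For a large constant $D$ define
$$Q_i(f)=V_i^{-1}\sum_{d(e)\le2^i}(\nabla_ef)^2,\qquad Q_i^\circ(f)=V_i^{-1}\sum_{2^i/D<d(e)\le2^i}(\nabla_ef)^2 .$$

**Lemma 2.2.** *The following hold if $D=D(a,A)$ is large enough.*

(1) $Q_i(f)\le C\min\{\|f\|^2,\Psi_i\mathcal D_0(f)\}$.

(2) $Q_{i+1}\le CQ_i$, *and* $Q_l\le CQ_i^\circ$ *for* $l\le i$.

(3) *There are linear operators $\Pi_i$ such that, whenever $d(x,y)\le 2^i$,*
$$\|f-\Pi_if\|^2+\Psi_i\mathcal D_0(\Pi_if)+V_i(\Pi_if(x)-\Pi_if(y))^2\le CQ_i(f),\qquad \|\Pi_if\|^2\le C\|f\|_1^2/V_i .$$

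(4) $Q_l\le C(\Psi_l/\Psi_i)Q_i$ *for* $l\ge i$.

*Proof.* Let $Y$ be a maximal $2^i$-separated set. The balls $B(z,2^i)$, $z\in Y$, cover $\Gamma$, and any fixed dilates of them have bounded overlap. Part (1) follows from (V), and from (P) summed over the balls $B(z,2^{i+1})$.

(2) For $i\le2$, both $Q_i$ and $Q_{i+1}$ are comparable to $\mathcal D_0$. Let $i\ge3$ and $d(x,y)\le2^{i+1}$. Join $x$ to $y$ by eight steps of length at most $2^{i-2}$, and compare the averages of $f$ over the balls of radius $2^{i-2}$ about successive points. Only pairs at distance at most $2^i$ are involved. Summing over $x,y$ gives $Q_{i+1}\le CQ_i$.

If $2^i<D$, then $Q_i^\circ=Q_i$ and the second claim is clear. Otherwise let $l<i$ and $d(x,y)\le2^l$. By (V), at least $cV_i$ points $z$ have both $d(z,x)$ and $d(z,y)$ in $(2^i/D,2^i]$. Average the inequality
$$(f(x)-f(y))^2\le2(f(x)-f(z))^2+2(f(y)-f(z))^2$$
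over these $z$, and sum over $x,y$. This gives $Q_l\le CQ_i^\circ$. The case $l=i$ follows from $Q_i\le CQ_{i-1}$.

(3) Let $\varphi_z$ be the function in (C) for $B(z,2^i)$, and put $\chi_z=\varphi_z/\sum_{z'\in Y}\varphi_{z'}$. Then $\sum_z\chi_z=1$ and $\mathcal D_0(\chi_z)\le CV_i/\Psi_i$. Set $\Pi_if=\sum_zf_z\chi_z$, where $f_z$ is the average of $f$ over $B(z,2^i)$. By Jensen's inequality,
$$\sum_{z\in Y}\sum_{x\in B(z,2^{i+1})}(f(x)-f_z)^2+V_i\sum_{z,z'\in Y,\ d(z,z')\le2^{i+3}}(f_z-f_{z'})^2\le CQ_{i+5}(f)\le CQ_i(f).$$
This gives the first estimate. The second follows from $\|\Pi_if\|_\infty\le C\|f\|_1/V_i$ and $\|\Pi_if\|_1\le C\|f\|_1$.

(4) Apply (1) to $\Pi_if$ and to $f-\Pi_if$, and use (3). ∎

For a summable sequence $\nu_i\ge0$, put
$$\mathcal D_\nu=\mathcal D_0+\sum_i\nu_iQ_i,\qquad S_l(\nu)=\frac{1+\sum_i\nu_i\Psi_{i\wedge l}}{\Psi_l},\qquad \rho_j(\nu)=1+\sum_{l=0}^j\frac1{V_lS_l(\nu)} .$$

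**Lemma 2.3.** *For $f\in\ell^2$, $m>0$, $l\geq 0$ and $d(x,y)\le2^j$,*
$$\|f\|^2\le C\mathcal D_\nu(f)/S_l(\nu)+C\|f\|_1^2/V_l, \tag{2.3}$$
$$f(x)^2\le C\Big(\rho_j(\nu)+\frac1{mV_j}\Big)\big(\mathcal D_\nu(f)+m\|f\|^2\big), \tag{2.4}$$
$$(f(x)-f(y))^2\le C\rho_j(\nu)\,\mathcal D_\nu(f). \tag{2.5}$$

*Proof.* Lemma 2.2 gives $S_l(\nu)Q_l\le C\mathcal D_\nu$. With part (3) of that lemma, this yields (2.3).

For (2.4) we use Nash's argument. Let $P_t$ be the Markov semigroup of $\mathcal D_\nu$, and put $u(t)=\|P_t\delta_x\|^2$. By (2.3), we have $-u'\ge cS_l(\nu)u$ as long as $u\ge C/V_l$. Let $t_l$ be the first time that $u\le C/V_l$, where we take $C\geq1$ so that $t_0=0$. Then
$$\int_{t_{l-1}}^{t_l}u\,\mathrm dt\le \frac{C}{V_lS_l(\nu)}.$$
The optimal constant in (2.4) is $2\int_0^\infty\mathrm e^{-2mt}u\,\mathrm dt$. Splitting this integral at $t_j$ proves (2.4).

For (2.5), let $h=f-\Pi_jf$ and $m=S_j(\nu)$. By Lemma 2.2,
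$$m\|h\|^2+\sum_{i>j}\nu_iQ_i(h)+\mathcal D_0(\Pi_jf)+\sum_{i\le j}\nu_iQ_i(\Pi_jf)\le CmQ_j(f)\le C\mathcal D_\nu(f).$$
So $\mathcal D_\nu(h)+m\|h\|^2\le C\mathcal D_\nu(f)$. Apply (2.4) to $h$ at $x$ and at $y$, and apply Lemma 2.2(3) to $\Pi_jf$. ∎

**Lemma 2.4.** *Let $\varphi_l$ be the function in (C) for $B(o,2^l)$, and let $\varphi=\sum_l\alpha_l\varphi_l$ be a finite sum with $\alpha_l\ge0$. Then*
$$\mathcal D_0(\varphi)\le C\sum_l\frac{\alpha_l^2V_l}{\Psi_l},\qquad \|\varphi\|^2\le C\sum_l\alpha_l^2V_l,\qquad Q_{i+1}(\varphi)\le C\sum_l\alpha_l^2V_l\frac{\Psi_{i\wedge l}}{\Psi_l},$$
$$\sum_{x\in B(o,2^{l+1})}\Theta(d(o,x))^{-1/2}\le \frac{CV_l}{\Theta_l^{1/2}},\qquad\sum_x\frac{\varphi(x)^2}{\Theta(d(o,x))^{1/2}}\le C\sum_l\frac{\alpha_l^2V_l}{\Theta_l^{1/2}} .$$

*Proof.* On each edge of $\Gamma$, at most three of the $\varphi_l$ have nonzero gradient. This gives the first bound.

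The numbers $U_l=V_l\Theta_l^{-1/2}$ satisfy $U_{l+1}\ge\sqrt2\,U_l$, which gives the fourth bound. The last sum is then at most
$$C\sum_{l,l'}\alpha_l\alpha_{l'}U_{l\wedge l'}\le C\sum_{l,l'}2^{-|l-l'|/4}\alpha_l\alpha_{l'}\sqrt{U_lU_{l'}}\le C\sum_l\alpha_l^2U_l .$$
The same argument with $U_l=V_l$ bounds $\|\varphi\|^2$. For $Q_{i+1}$, split $\varphi$ into the terms with $l<i$ and those with $l\ge i$, and use Lemma 2.2(1). ∎

### 2.3. Two differential inequalities

For fixed $m>0$ and a network form $\mathcal Q$, write
$$\|\xi\|_{\mathcal Q}^2=\sup_f\big(2\langle\xi,f\rangle-\mathcal Q(f)-m\|f\|^2\big).$$
For $e=\{x,y\}$ let $\partial_e=\delta_x-\delta_y$.

**Lemma 2.5 (adding edges).** *Give the pairs $e$ independent Poisson clocks with bounded rates $\omega_e(\tau)$, where $\int_0^\infty\omega_e\le\mu(e)$. Start from $\mathcal Q_0=\mathcal D_0$, and add conductance $2^{-k}$ to $e$ when its clock rings for the $k$-th time. Then, for finitely supported $\xi$,*
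$$\mathbb E\|\xi\|^2_{\mathcal Q_\tau}\le\|\xi\|^2_{\bar{\mathcal Q}_\tau},\qquad\text{where}\quad\bar{\mathcal Q}_\tau(f)=\mathcal D_0(f)+\sum_e(\nabla_ef)^2\int_0^\tau\frac{\omega_e(v)\,\mathrm dv}{2\mathrm e^A+\mathbb E\|\partial_e\|^2_{\mathcal Q_v}} .$$

*Proof.* Suppose first that only finitely many clocks run. Let $G$ be the inverse of the operator associated with $\mathcal Q_\tau+m\|\cdot\|^2$, and let $\bar G=\mathbb EG$. Both are bounded and have bounded inverses. Let $N_e$ be the number of rings of $e$ so far.

The Sherman–Morrison formula and the Cauchy–Schwarz inequality give, for every $\xi\in\ell^2$,
$$-\frac{\mathrm d}{\mathrm d\tau}\langle\xi,\bar G\xi\rangle=\sum_e\omega_e\,\mathbb E\frac{\langle\xi,G\partial_e\rangle^2}{2^{N_e+1}+\langle\partial_e,G\partial_e\rangle}\ge\sum_e\frac{\omega_e\langle\xi,\bar G\partial_e\rangle^2}{2\mathrm e^A+\langle\partial_e,\bar G\partial_e\rangle}.$$
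Here we used $\mathbb E2^{N_e}\le\mathrm e^A$. Take $\xi=\bar G^{-1}f$. The left side becomes $\frac{\mathrm d}{\mathrm d\tau}\langle f,\bar G^{-1}f\rangle$ with $f$ held fixed, and $\langle\xi,\bar G\partial_e\rangle=\nabla_ef$. Integrating and inverting proves the claim.

As the set of running clocks increases, both $\mathcal Q_\tau$ and $\bar{\mathcal Q}_\tau$ increase. The general case follows by taking the limit. ∎

For the second inequality, let $F$ be a finite set of pairs. Let $u_0,u_*$ and $u_e$, $e\in F$, be positive $C^1$ functions of $\tau$ with negative derivatives, and write $W[u]=u^2/|u'|$. At time $\tau$, let the $N_e$ be independent Poisson variables with means $u_e$, and put
$$\mathcal Q(f)=u_0\mathcal D_0(f)+\sum_{e\in F}N_e(\nabla_ef)^2.$$
Fix a finite set $Z$ and finitely supported functions $\varphi,\psi$. Define
$$\mathcal C=\min_{f=\varphi\text{ on }Z}\big(\mathcal Q(f)+u_*\|f-\psi\|^2\big),\qquad R_e^Z=\sup_{f=0\text{ on }Z}\frac{(\nabla_ef)^2}{\mathcal Q(f)+u_*\|f\|^2}.$$

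**Lemma 2.6 (removing edges).** *If $\mathbb E\mathcal C>0$, then $\frac{\mathrm d}{\mathrm d\tau}(\mathbb E\mathcal C)^{-1}\ge H^{-1}$, where*
$$H=W[u_0]\,\mathcal D_0(\varphi)+W[u_*]\,\|\varphi-\psi\|^2+\sum_{e\in F}W[u_e]\,(\nabla_e\varphi)^2\,\mathbb E\frac1{1+R_e^Z}.$$

*Proof.* Let $h$ be the minimizer. Adding one copy of $e$ is a rank-one perturbation. It increases $\mathcal C$ by $(\nabla_eh)^2/(1+R^Z_e)$, and it divides $\nabla_eh$ by $1+R_e^Z$. Therefore
$$-\frac{\mathrm d}{\mathrm d\tau}\mathbb E\mathcal C=|u_0'|\,\mathbb E\mathcal D_0(h)+|u_*'|\,\mathbb E\|h-\psi\|^2+\sum_e|u_e'|\,\mathbb E\frac{(\nabla_eh)^2}{1+R_e^Z}.$$
Testing the Euler–Lagrange equation with $h-\varphi$ gives $\mathcal C=\mathcal Q(h,\varphi)+u_*\langle h-\psi,\varphi-\psi\rangle$. By the Poisson identity $\mathbb E[N\Phi(N)]=\mathbb E[N]\,\mathbb E[\Phi(N+1)]$,
$$\mathbb E\mathcal C=u_0\,\mathbb E\mathcal D_0(h,\varphi)+u_*\,\mathbb E\langle h-\psi,\varphi-\psi\rangle+\sum_eu_e\,\nabla_e\varphi\;\mathbb E\frac{\nabla_eh}{1+R_e^Z}.$$
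The Cauchy–Schwarz inequality now gives $(\mathbb E\mathcal C)^2\le-H\frac{\mathrm d}{\mathrm d\tau}\mathbb E\mathcal C$. ∎

## 3. Proof of Theorem 1.1

### 3.1. Upper bounds

The aim of this subsection is the following estimate.

**Proposition 3.1.** *There is $\kappa_0=\kappa_0(a,w,A)>0$ such that, for $\kappa\le\kappa_0$, $m>0$, $r\ge1$ and $d(x,y)\le r$,*
$$\mathbb ER(x,y)\le C\Theta_\kappa(r),\qquad\mathbb EG_m(x)\le C\big(\Theta_\kappa(r)+m^{-1}r^{-a}\big).$$

We add the edges from short to long. Fix $m>0$. During the time interval $[i,i+1]$, let each pair with $2^i/D<d(e)\le2^i$ ring at rate $c_1\lambda_i/V_i$.

Each pair takes part in boundedly many intervals. So $\int\omega_e\le\mu(e)$ if $c_1$ is small. The total conductance added to a pair is less than one, so there is a coupling in which $\mathcal Q_\tau\le2\mathcal D$ for all $\tau$.

Define $\nu_i(\tau)$ to vanish before time $i$, to be constant after time $i+1$, and to satisfy
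$$\nu_i'(\tau)=c_1\lambda_i\Big(2\mathrm e^A+\sup_{d(e)\le2^i}\mathbb E\|\partial_e\|^2_{\mathcal Q_\tau}\Big)^{-1}$$
in between. By Lemma 2.2(2), $\bar{\mathcal Q}_\tau\ge c\,\mathcal D_{\nu(\tau)}$. By Lemma 2.5 and (2.5), the supremum above is at most $C\rho_i(\nu(\tau))$. Hence
$$\rho_i(\nu(\tau))\,\nu_i'(\tau)\ge c\lambda_i\qquad\text{for a.e. }\tau\in(i,i+1). \tag{3.1}$$

Write $\nu=\nu(\infty)$, $\rho_i=\rho_i(\nu)$ and $\Lambda_n=\sum_{i\ge n}\nu_i$. Inequality (3.1) involves the resistance at the moment of insertion, which can be much larger than the final value $\rho_i$. The next lemma shows that this costs only a constant factor in tail sums.

**Lemma 3.2.** *For every $n\ge0$, we have $\sum_{i\ge n}\lambda_i/\rho_i\le C\Lambda_n$.*

*Proof.* If $\Lambda_n=0$, then $\lambda_i=0$ for all $i\ge n$. So assume $\Lambda_n>0$. Write $S_l[\tau]=S_l(\nu(\tau))$. For $\tau\ge n$,
$$S_l[n]\le S_l[\tau]\le S_l(\nu)\le S_l[n]+\Lambda_n .$$
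Let $l_0$ be the least $l$ with $S_l[n]<\Lambda_n$. By (3.1),
$$c\sum_{i\ge n}\frac{\lambda_i}{\rho_i}\le\sum_{i\ge n}\frac1{\rho_i}\int_i^{i+1}\Big(1+\sum_{l\le i}\frac1{V_lS_l[\tau]}\Big)\mathrm d\nu_i(\tau).$$
For $l<l_0$ we have $S_l[\tau]\ge S_l(\nu)/2$. So these terms, together with the constant $1$, contribute at most $2\Lambda_n$.

For $l\le i$ we have $\mathrm dS_l[\tau]=\mathrm d\nu_i(\tau)$ on $[i,i+1]$. The remaining terms therefore contribute at most
$$\frac1{\rho_{l_0}}\sum_{l\ge l_0}\frac1{V_l}\log\frac{2\Lambda_n}{S_l[n]}. \tag{3.2}$$
If $l_0\ge1$, then $S_l[n]\ge2^{-w(l-l_0+1)}\Lambda_n$ and $\rho_{l_0}\ge1/(2V_{l_0}\Lambda_n)$. If $l_0=0$, then $\Lambda_n>1$, $S_l[n]\ge2^{-wl}$ and $\rho_0\ge1$. In both cases (3.2) is at most $C\Lambda_n$. ∎

*Proof of Proposition 3.1.* With the convention $\Psi_{-1}=0$, Lemma 3.2 gives
$$\Psi_lS_l(\nu)=1+\sum_{n\le l}(\Psi_n-\Psi_{n-1})\Lambda_n\ge1+c\sum_i\frac{\lambda_i\Psi_{i\wedge l}}{\rho_i}.$$
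Summation by parts, Lemma 3.2 and the bound $\Lambda_n\le S_n(\nu)$ give
$$\sum_{i\ge l}\lambda_i=\rho_l\sum_{i\ge l}\frac{\lambda_i}{\rho_i}+\sum_{n>l}\frac1{V_nS_n(\nu)}\sum_{i\ge n}\frac{\lambda_i}{\rho_i}\le C\big(\rho_lS_l(\nu)+V_l^{-1}\big)\le C\rho_lS_l(\nu).$$
Combining the two displays, we obtain
$$C_1\Psi_lS_l(\nu)\ge1+\sum_i\frac{\lambda_i\Psi_{i\wedge l}}{\rho_{i\wedge l}} . \tag{3.3}$$

We now show by induction that $\rho_l\le C_2\Theta_l$. Note that $\rho_0\le2$, and that $\rho_{l+1}\le3\rho_l$ because $\zeta\le1$. If the bound holds below $l$, then $\rho_n\le3C_2\Theta_n$ for all $n\le l$.

For $\kappa\le\kappa_0:=1/(6C_2)$, inequalities (3.3) and (2.1) then give $C_1S_n(\nu)\ge S_n$ for $n\le l$. Thus, by Lemma 2.1,
$$\rho_l\le1+C_1\sum_{n\le l}\Delta_n\le(1+CC_1)\Theta_l .$$
Taking $C_2=2+CC_1$ closes the induction.

Finally, apply Lemma 2.5 as $\tau\to\infty$. With $\xi=\delta_x$ and (2.4), this bounds $\mathbb EG_m(x)$. With $\xi=\delta_x-\delta_y$ and (2.5), it gives a bound that is uniform in $m$. Letting $m\downarrow0$ bounds $\mathbb ER(x,y)$. ∎

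### 3.2. Lower bounds

Let $\mathcal D^*$ be the form of $\Gamma$ together with independent Poisson$(\mu(e))$ numbers of unit edges on all pairs $e$. We may couple so that $\mathcal D\le\mathcal D^*$. Put
$$\mathcal C_m(x,y)=\min\{\mathcal D^*(f)+m\|f\|^2:\ f(x)=1,\ f(y)=0\}.$$

**Proposition 3.3.** *There is $K_0=K_0(a,w,A)\geq 1$ such that, for $\kappa\ge K_0$, $r\ge1$, $0<m\le S_\kappa(r)$ and $d(x,y)\ge r$,*
$$1+\frac1{\mathbb E\,\mathcal C_m(x,y)}\ge c\,\Theta_\kappa(r).$$

We will start from twice the required intensities and remove the excess. The schedule for this removal is read off from the effective medium.

**The schedule.** Let $b=64$ and $j_k=\min\{j\geq 0:\Theta_j\ge b^k\}$. Since $\Theta_{j+1}\le2\Theta_j$, whenever $j_k$ is finite we have
$$b^k\le\Theta_{j_k}<2b^k,\qquad j_{k+1}\ge j_k+6 .$$
Let $k_*$ be the largest $k\ge1$ with $2^{j_k+2}\le r$. If there is no such $k$, then $\Theta(r)\le8b$ and Proposition 3.3 is trivial. Otherwise $\Theta(r)\le8b^{k_*+1}$ and $m\le S_{j_{k_*}}$.

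Give class $i$ the label
$$k(i)=\max\{k\le k_*:\ j_k+3\le i\},$$
with $k(i)=0$ if this set is empty. Put $\hat\sigma_k=\sigma_{j_k}$. Define
$$\eta_k=1\wedge\log(\hat\sigma_k/\hat\sigma_{k-1})\quad(1\le k\le k_*),\qquad \eta_k=0\quad(k>k_*),$$
and
$$\varepsilon_k=\sum_{n\ge0}2^{-n-1}\eta_{k+n}\le1,\qquad T_0=0,\qquad T_k=\varepsilon_1+\dots+\varepsilon_k .$$
Most of the excess with label $k$ will be removed near time $T_k$. Since $0\le\eta_k\le1$, for $q\le k$ we have
$$\tfrac12(\eta_{q+1}+\dots+\eta_k)\le T_k-T_q\le1+\eta_{q+1}+\dots+\eta_k. \tag{3.4}$$

The next lemma contains everything we need about this schedule.

**Lemma 3.4.** *Let $1\le k\le k_*$, $j_{k-1}\le l<j_k$ and $0<v\le1$. Put $\theta_0=1$ and $\theta_q=1\wedge(v+T_k-T_q)^2$ for $1\le q<k$. Put*
$$q(i)=k(i)\wedge(k-1),\qquad\pi_i=\frac{\kappa\lambda_i\Psi_{i\wedge l}}{\sigma_l\,\Theta_{i\wedge l}} .$$
*Then*
$$\frac{1+T_k^2}{\sigma_l}+\big(1+(T_{k_*}-T_k)^2\big)\frac m{S_l}\le C,\qquad\sum_i\big(1+(T_k-T_{k(i)})^2\big)\frac{\pi_i}{\theta_{q(i)}}\le\frac Cv .$$

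*Proof.* By (2.1), $\sum_i\pi_i\le1$.

*Earlier labels.* For $q\le k-1$, (3.4) gives
$$\sigma_l\ge\hat\sigma_{k-1}\ge\hat\sigma_q\,\mathrm e^{T_k-T_q-2}.$$
With $q=0$, this bounds $(1+T_k^2)/\sigma_l$.

If $k(i)\le q\le k-3$, then $i\le j_{q+2}\le l$. So (2.1) gives
$$\sum_{k(i)\le q}\pi_i\le\frac{\hat\sigma_{q+2}}{\sigma_l}\le\mathrm e^{4-(T_k-T_q)}.$$
The last bound is trivial for $k-2\le q\le k$. It follows that
$$\sum_{k(i)\le k}\big(1+(T_k-T_{k(i)})^2\big)\pi_i\le C. \tag{3.5}$$

*Nearby labels.* Let $1\le q\le k-1$. Apply (2.2) to $j_q<l+1$. Since $\Psi_n/\Theta_n$ is increasing in $n$ and $\sigma_{l+1}\le2^w\sigma_l$, we get
$$\sum_{k(i)\ge q}\pi_i\le C\Big(1-\frac{\hat\sigma_q}{\sigma_{l+1}}\Big)\le C\Big(1-\frac{\hat\sigma_q}{\hat\sigma_k}\Big)\le C(\eta_{q+1}+\dots+\eta_k)\le C(T_k-T_q).$$
Put $X_i=T_k-T_{q(i)}$. The classes with $q(i)\ge1$ and $X_i\le x$ thus have total weight at most $Cx$. Hence
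$$\sum_{q(i)\ge1}\frac{\pi_i}{(v+X_i)^2}\le\int_0^\infty\frac{2Cx}{(v+x)^3}\,\mathrm dx=\frac Cv. \tag{3.6}$$
We have $1/\theta_{q(i)}\le1+\mathbf 1_{\{q(i)\ge1\}}(v+X_i)^{-2}$. Also $0\le T_k-T_{k(i)}\le X_i$ when $k(i)\le k$. So (3.5) and (3.6) bound the part of the sum with $k(i)\le k$ by $C/v$.

*Later labels.* Let $q=k+n\le k_*$ with $n\ge1$. By Lemma 2.1,
$$b^q\le C\sum_{j_{q-1}\le l'<j_q}\Delta_{l'}\le\frac C{V_{j_{q-1}}S_{j_q}},\qquad\frac1{S_l}\le V_l\Theta_l\le2V_{j_k}b^k .$$
Since $V_{j_{q-1}}\ge b^{n-1}V_{j_k}$, this gives
$$S_{j_q}/S_l\le Cb^{-2n}. \tag{3.7}$$
Taking $q=k_*$ bounds the term containing $m$. If $k=k_*$, we use $m\le S_l$ instead.

Next apply (2.2) to $j_q-1<j_q$. Since $\hat\sigma_q-\hat\sigma_{q-1}\le\eta_q\hat\sigma_q$, we get
$$\kappa\sum_{i\ge j_q}\lambda_i\le Cb^q\eta_qS_{j_q}.$$
Together with (3.7) and $\Theta_l\ge b^{k-1}$, this yields
$$\sum_{k(i)=q}\pi_i\le\frac{\kappa\sum_{i\ge j_q}\lambda_i}{S_l\Theta_l}\le Cb^{-n}\eta_{k+n}.$$
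For these classes, $T_{k(i)}-T_k\le n$ and $1/\theta_{q(i)}\le1+(v+\varepsilon_k)^{-2}$. Their total contribution is therefore at most
$$C\big(1+(v+\varepsilon_k)^{-2}\big)\sum_{n\ge1}(1+n^2)b^{-n}\eta_{k+n}\le C\big(1+(v+\varepsilon_k)^{-2}\big)\varepsilon_k\le\frac Cv .\qquad∎$$

*Proof of Proposition 3.3.* It suffices to keep the Poisson edges only on a finite set $F$ of pairs with $\mu(e)>0$, and to prove a bound that does not depend on $F$.

Let $u(\tau)=\frac32-\frac1\pi\arctan\tau$. Then $1<u<2$ and $W[u]\le4\pi(1+\tau^2)$. In the setting of Lemma 2.6, take
$$u_0=u(\tau),\qquad u_*=m\,u(\tau-T_{k_*}),\qquad u_e=\mu(e)\,u(\tau-T_{k(i)})\quad\text{for }e\text{ of class }i .$$
Let $\mathcal C^\tau(x,y)$ be the minimum of $\mathcal Q(f)+u_*\|f\|^2$ subject to $f(x)=1$ and $f(y)=0$. Put
$$Y(\tau,\ell)=1+\inf_{d(x,y)\ge\ell}\frac1{\mathbb E\,\mathcal C^\tau(x,y)}\quad(\ell>0),\qquad Y(\tau,0)=1 .$$
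This is non-decreasing in both variables. We claim that, for some $\gamma=\gamma(a,w,A)\in(0,1]$ and all $\kappa\ge1/\gamma$,
$$Y(T_k+v,\,2^{j_k+2})\ge\gamma\,b^k(1\wedge v^2)\qquad(1\le k\le k_*,\ v>0). \tag{3.8}$$
Since $u>1$, the network at any time dominates the original one restricted to $F$. So the case $k=k_*$, $v=1$ proves the proposition with $K_0=1/\gamma$.

We prove (3.8) by induction on $k$. By monotonicity we may assume $v\le1$. Put $\tau=T_k+v$ and $j=j_k$, and use the notation of Lemma 3.4. For $0\le q<k$, the induction hypothesis gives
$$Y(\tau,\ell)\ge\gamma b^q\theta_q\qquad\text{if }q=0\text{ or }\ell\ge2^{j_q+2}. \tag{3.9}$$

Fix $o,o'$ with $d(o,o')\ge2^{j+2}$. We apply Lemma 2.6 with $Z=\{o,o'\}$, $\psi=0$ and
$$\varphi=\sum_{l\in I}\alpha_l\varphi_l,\qquad I=\{j_{k-1},\dots,j-1\},\qquad\alpha_l=\frac{\Delta_l}{\sum_{l'\in I}\Delta_{l'}},$$
where the $\varphi_l$ are centred at $o$. Then $\varphi(o)=1$, and $\varphi$ is supported in $B(o,2^j)$. By Lemma 2.1,
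$$\sum_{l\in I}\alpha_l^2V_lS_l=\Big(\sum_{l\in I}\Delta_l\Big)^{-1}\le Cb^{-k}. \tag{3.10}$$

*Step 1: bounding $R_e^Z$.* Let $e=\{x,x'\}$ with $x\notin Z$. The minimizers for $\mathcal C^\tau(x,x')$, $\mathcal C^\tau(x,o)$ and $\mathcal C^\tau(x,o')$ take values in $[0,1]$. Their pointwise minimum equals $1$ at $x$ and vanishes at $x',o,o'$. Its energy is at most the sum of the three energies. So $1/R_e^Z$ is at most that sum, and
$$\mathbb E\frac1{1+R^Z_e}\le\frac4{Y(\tau,\ell)},\qquad\ell=\min\{d(x,x'),d(x,o),d(x,o')\}. \tag{3.11}$$
This also holds trivially if $x\in Z$. Either endpoint of $e$ may be used as $x$.

*Step 2: pairs with no endpoint in $B(o',2^j)$.* Let $e$ be such a pair, of class $i$. Apply (3.11) to the endpoint farther from $o$. Then $\ell\ge\min\{2^{i-1},2^j\}$, so (3.9) applies with $q=q(i)$.

The definition of the labels gives $b^{q(i)}\ge c\,\Theta_{i\wedge j}$. By Lemma 2.4, the sum of $\mu(e)(\nabla_e\varphi)^2\,\mathbb E(1+R_e^Z)^{-1}$ over these pairs of class $i$ is at most
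$$\frac{C\lambda_iQ_{i+1}(\varphi)}{\gamma\theta_{q(i)}\Theta_{i\wedge j}}\le\frac{C\lambda_i}{\gamma\theta_{q(i)}}\sum_{l\in I}\alpha_l^2V_l\frac{\Psi_{i\wedge l}}{\Psi_l\,\Theta_{i\wedge l}}. \tag{3.12}$$

*Step 3: the remaining pairs.* A remaining pair with $\nabla_e\varphi\ne0$ joins some $x\in B(o,2^j)$ to some $x'\in B(o',2^j)$. Its class satisfies $i>j$, so $q(i)=k-1$.

For $0\le\ell\le2^j$, the largest admissible $q$ in (3.9) gives $Y(\tau,\ell)\ge c\gamma\theta_{k-1}\Theta(\ell)$. Apply (3.11) to both endpoints and take the geometric mean. This gives
$$\mathbb E\frac1{1+R_e^Z}\le\frac{C}{\gamma\theta_{k-1}\,\Theta(d(o,x))^{1/2}\,\Theta(d(o',x'))^{1/2}} .$$
By Lemma 2.4, the corresponding sum over these pairs of class $i$ is at most
$$\frac{C\lambda_i}{\gamma\theta_{k-1}V_i}\cdot\frac{V_j}{\Theta_j^{1/2}}\sum_{l\in I}\frac{\alpha_l^2V_l}{\Theta_l^{1/2}} .$$
Since $l<j<i$, this is again bounded by the right side of (3.12).

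*Step 4: conclusion.* Use Lemma 2.4 for the first two terms of $H$, and Steps 2 and 3 for the third. We obtain
$$H\le C\sum_{l\in I}\alpha_l^2V_lS_l\bigg[\frac{1+T_k^2}{\sigma_l}+\big(1+(T_{k_*}-T_k)^2\big)\frac m{S_l}+\frac1{\gamma\kappa}\sum_i\big(1+(T_k-T_{k(i)})^2\big)\frac{\pi_i}{\theta_{q(i)}}\bigg].$$
Lemma 3.4 and (3.10) give
$$H\le C_3b^{-k}\Big(1+\frac1{\gamma\kappa v}\Big),$$
where $C_3\ge1$ does not depend on $\gamma$, $\kappa$, $k$ or $F$.

Choose $\gamma=1/(4C_3)$. For $\kappa\ge1/\gamma$ we then have $H^{-1}\ge2\gamma b^kv$. Integrating Lemma 2.6 from time $T_k$ gives
$$\frac1{\mathbb E\,\mathcal C^{T_k+v}(o,o')}\ge\gamma b^kv^2 .$$
This proves (3.8). ∎

*Proof of Theorem 1.1.* Take $K$ larger than $K_0$, $1/\kappa_0$ and the resulting constant prefactors.

The upper bounds follow from Proposition 3.1. For the Green function, note that $m\ge S_\kappa(r)$ and $g(r)\ge r^\zeta$ imply $m^{-1}r^{-a}\le\Theta_\kappa(r)$.

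For the lower bounds, take $m\le S_K(r)$ and $d(x,y)\ge r$. Both $1/R(x,y)$ and $1/G_m(x)$ are at most $\mathcal C_m(x,y)$. By Jensen's inequality and Proposition 3.3,
$$\mathbb E\frac{\mathcal C_m(x,y)}{1+\mathcal C_m(x,y)}\le\frac1{1+1/\mathbb E\,\mathcal C_m(x,y)}\le\frac C{\Theta_K(r)} . \tag{3.13}$$
The middle inequality in (1.2) is also Jensen's inequality. ∎

## 4. Proofs of Corollary 1.2 and Theorem 1.3

Throughout this section, $J(r)=1\wedge\beta r^{-s}$.

*Proof of Corollary 1.2.* (1) For $r\ge r_0(\beta)$ we have $M(r)\asymp\beta g(r)$, with constants independent of $\beta$. Also
$$\int_1^r\frac{\mathrm dg}{g+\kappa\beta g}=\frac{\log g(r)}{1+\kappa\beta}.$$
The range $[1,r_0]$ affects only the prefactors, so the claim follows from Theorem 1.1.

(2) For $r\ge r_0(\beta)$ we have $M(r)\asymp\beta r^{\zeta-\varepsilon}$, uniformly in $\beta$ and $\varepsilon$. Replacing $g(u)$ by $u^\zeta/\zeta$ in the denominator of (1.1) changes the integrand by $O(u^{-1-\zeta})$, which is integrable. It remains to use
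$$\int_1^r\frac{u^{\zeta-1}\,\mathrm du}{u^\zeta/\zeta+\kappa\beta u^{\zeta-\varepsilon}}=\frac\zeta\varepsilon\log\frac{r^\varepsilon+\zeta\kappa\beta}{1+\zeta\kappa\beta}.\qquad∎$$

From now on, prefactors may depend on $\beta$ and $s$. We start with a lower bound on the heat kernel.

**Lemma 4.1.** *Let $\kappa$ be the constant $K_0$ of Proposition 3.3, with $A$ replaced by $2A$. Then $\bar p(1/S_\kappa(2^n))\ge c2^{-an}$ for all large $n$.*

*Proof.* Let $m=S_n$, and let $j=n+L$ for a constant $L$ chosen below. Let $\varphi$ be the function in (C) for a ball of radius $2^j$. Apply Lemma 2.6 on $0\le\tau\le1$, with $Z=\varnothing$, $\psi=\varphi$ and
$$u_0=2-\tau,\qquad u_*=(2-\tau)m,\qquad u_e=(2-\tau)\mu(e).$$
Using (3.13) for the intensities $2\mu$, we get $\mathbb E(1+R_e^\varnothing)^{-1}\le C/\Theta_{i\wedge n}$ for $e$ of class $i$. Lemma 2.4 and (2.1) then give
$$H\le CV_jS_j\frac{\Theta_j}{\Theta_n}=CmV_j\,\frac{S_j\Theta_j}{S_n\Theta_n}.$$

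The function $S\Theta=(g+\kappa M)/r^w$ is comparable to a negative power of $r$, possibly multiplied by $\log r$. So for large $L$ we have $H\le m\|\varphi\|^2/4$. Integrating Lemma 2.6 and letting $F$ increase, we obtain
$$\mathbb E\min_f\big(\mathcal D(f)+m\|f-\varphi\|^2\big)\le m\|\varphi\|^2/4 .$$

Let $\mathsf m_\varphi$ be the spectral measure of $\varphi$ for the Laplacian of the LRP graph. The minimum above equals
$$\int\frac{m\lambda}{m+\lambda}\,\mathsf m_\varphi(\mathrm d\lambda)\ge\frac m2\,\mathsf m_\varphi((m,\infty)).$$
Thus $\mathbb E\,\mathsf m_\varphi([0,m])\ge\|\varphi\|^2/2$, and consequently
$$\mathbb E\sum_{x,y}\varphi(x)p_{1/m}(x,y)\varphi(y)\ge cV_j .$$
Since $2p_t(x,y)\le p_t(x,x)+p_t(y,y)$, the left side is at most $CV_j^2\,\bar p(1/m)$. ∎

The estimates of Section 3 give matching upper bounds except when the long edges dominate. The next lemma covers that case.

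**Lemma 4.2.** *If $z=s-a<\min\{a,w\}$, then $\bar p(t)\le t^{-a/z+o(1)}$.*

*Proof.* Fix $x$ and $\varepsilon\in(0,1)$, and let $t$ be large. Put $N=\lceil t^3\rceil$, $\ell=t^L$ and $B=B(x,N\ell)$, where $L$ is a large constant.

We first show that the walk rarely leaves $B$. Reveal the edges at a vertex when the walk first visits it. The probability that one of the first $N$ vertices visited has an edge longer than $\ell$ is at most $CN\ell^{-z}$. Except with superpolynomially small probability, all degrees in $B$ are at most $t$, and the walk makes fewer than $N$ jumps in $B$ by time $t$. So for large $L$, the annealed probability of leaving $B$ by time $t$ is at most $t^{-a/z}$.

Now let $\omega=t^{-\varepsilon}$. Let $\mathcal D^\omega\le\mathcal D$ be the form that gives weight $1$ to the edges of $\Gamma$ and weight $\omega$ to the other LRP edges. By Lemma 2.2(2), $\mathbb E\mathcal D^\omega\ge c\,\mathcal D_\nu$ with $\nu_i=\omega\lambda_i$.

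Choose $\theta<1$ with $(1-\theta)w+\theta z<a$. Then
$$S_l(\nu)\ge2^{-wl}+c\,\omega2^{-zl}\ge c\,\omega^\theta2^{-((1-\theta)w+\theta z)l},$$
so $\sup_j\rho_j(\nu)\le C\omega^{-\theta}$. By (2.5), each random summand of $\mathcal D^\omega$ is at most $C\omega^{1-\theta}\,\mathbb E\mathcal D^\omega$ as a quadratic form.

We use the matrix Chernoff bound [Tro12, Theorem 1.1] in the following form. Suppose that independent positive semidefinite $n\times n$ matrices have norms at most $\varrho$, and that their sum has mean equal to the identity. Then the sum has least eigenvalue at least $1/2$, except with probability at most $n\,\mathrm e^{-1/(8\varrho)}$.

Apply this on the space of functions supported in $B$, after normalizing by $\mathbb E\mathcal D^\omega$. We split $\mathcal D_0$ into small equal pieces and pass to the limit from finite sums. Except with superpolynomially small probability, we get $\mathcal D\ge c\,\mathcal D_\nu$ on that space. On this event, (2.3) gives
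$$\|f\|^2\le C\omega^{-1}2^{zl}\,\mathcal D(f)+C2^{-al}\|f\|_1^2$$
for all $l$ and all $f$ supported in $B$.

Nash's argument, as in Lemma 2.3, then bounds the heat kernel killed outside $B$ by $C(\omega t)^{-a/z}$. Adding the exit probability and the exceptional probability gives $\bar p(t)\le Ct^{-(1-\varepsilon)a/z}$. Since $\varepsilon$ was arbitrary, the lemma follows. ∎

*Proof of Theorem 1.3.* We begin with lower bounds on $\bar p$. By (1.1) and the computation in Corollary 1.2(1), for large $r$ we have
$$\frac1{S_\kappa(r)}\ge c\cdot\begin{cases}r^{s-a},& s<\min\{2a,a+w\},\\ r^w/\log r,& w\le a,\ s\ge a+w,\\ r^w,& w>a,\ s>2a,\\ r^{a+\zeta\delta_-},& w>a,\ s=2a.\end{cases}$$
The first two lines use only $\Theta_\kappa\ge1$. In the third, $M/g$ decays polynomially, so $\Theta_\kappa\asymp g$. Since $\bar p$ is non-increasing, Lemma 4.1 gives all the stated upper bounds on $\overline d_s$.

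For the other direction, (2.3) with $\nu=0$ and Nash's argument give $\bar p(t)\le Ct^{-a/w}$ for every kernel. Together with Lemma 4.2, this proves part (1).

Finally, let $w>a$ and $s=2a$. Since $p_t(x,x)$ is non-increasing in $t$, Proposition 3.1 gives
$$\bar p(t)\le\frac{\mathrm e}t\sup_x\mathbb EG_{1/t}(x)\le C\Big(\frac{r^{\zeta\delta_+}}t+r^{-a}\Big).$$
Choosing $r=t^{1/(a+\zeta\delta_+)}$ proves part (2). ∎
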